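\documentclass[leqno,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\fa}{\mathfrak a^*}
\newcommand{\fac}{\mathfrak a_{\mathbb C}^*}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\la}{\lambda}
\newcommand{\one}{\mathbf 1}
\renewcommand{\Re}{\operatorname{Re}}

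\begin{document}
\title{Shintani functions, Gamma factors, and the Plancherel formula for complex spherical spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $H\subset G$ be complex reductive groups such that $G/H$ is spherical. We prove the Plancherel formula for $L^2(G/H)$. There is one induced representation for each unitary character of a torus modulo the little Weyl group, and the density is the squared absolute value of Weyl's dimension polynomial. In particular there are no discrete series. We also prove an inversion formula for the Shintani functions of $G/H$. Its density is a quotient of Gamma factors, which we read off from the facets of the weight cone. The proofs use no classification.
\end{abstract}

\noindent{\bf MSC 2020;} primary 22E46; secondary 43A85, 14M27, 11F70.

\tableofcontents

\section{Introduction}

This article decomposes $L^2(G/H)$ explicitly for every spherical pair $H\subset G$ of complex reductive groups. The main step is an exact normalization of Shintani functions.

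Shintani functions for a pair $G_1\supset G'$ were studied by Murase--Sugano \cite{MS}. Kobayashi \cite{Ko} realized them as eigenfunctions on $(G_1\times G')/\operatorname{diag}G'$, and proved that they always form finite-dimensional spaces exactly when this space is real spherical. For $G_1=G'$ they are zonal spherical functions. In that theory finite-dimensionality is followed by a product formula for the $c$-function and by an inversion theorem. We establish both for all affine homogeneous spherical spaces of complex groups, and then pass from $K$-invariant functions to the whole of $L^2$.

Let $G$ be a connected complex reductive group and $H$ a reductive algebraic subgroup. Assume that a Borel subgroup $B$ has an open orbit in $X=G/H$. Put $o=eH$, and fix an invariant measure $dx$ and a maximal compact subgroup $K$ such that $K\cap H$ is maximal compact in $H$.

The module $\C[X]$ is multiplicity-free. Its highest weights form a monoid $\Lambda^+$, which spans a lattice $\Lambda$, a real vector space $\fa$ and a convex cone $\cC\subset\fa$. Choose rational $B$-eigenfunctions $f_\nu$ of weight $\nu\in\Lambda$ with $f_{\nu+\nu'}=f_\nu f_{\nu'}$. Let $P\supset B$ be the common stabilizer of the lines $\C f_\nu$, and $\rho$ half the sum of the roots in its nilradical. Then $\rho\in\fa$. For $\la\in\rho+\Lambda^+$, let $V_\la\subset\C[X]$ be the summand of highest weight $\la-\rho$, and put
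\[
d(\la)=\dim V_\la .
\]
This is a polynomial in $\la$ by Weyl's formula. Let $\cZ$ be the algebra of $G$-invariant algebraic differential operators on $X$. By Knop's theorems (Section \ref{ss:knop}), $\cZ\simeq\C[\fac]^W$, where $W$ is the Weyl group of a root system $\Phi\subset\Lambda$.

For $\la\in\fac$ and $\nu\in\Lambda$ we write $\chi=(\la+\nu,\la)$, $\chi^{-1}=(-\la-\nu,-\la)$ and
\[
\Delta_\chi=f_\nu\,|f_{\la-\rho}|^2 ,
\]
where $\log|f_\la|$ is extended complex linearly in $\la$. This function is continuous when $\Re\la$ lies far inside $\cC$, and it continues meromorphically in $\la$ as a distribution \cite{At}. We also regard $\chi$ as the character $p\mapsto\nu(p)|\la(p)|^2$ of $P$, and denote by $\pi_\chi$ the representation obtained from it by normalized induction. The character is unitary when
\[
\la=-\tfrac12\nu+iy,\qquad y\in\fa .
\]
These characters form the unitary dual $\widehat A$ of the torus $A=\operatorname{Hom}(\Lambda,\C^\times)$. Let $\widehat A_+$ be the subset where $y$ lies in the open positive chamber of $\Phi$. Up to a null set it is a fundamental domain for $W$. For almost all $\chi\in\widehat A$ the representation $\pi_\chi$ is irreducible, and we can define $\cF_\chi:C_c^\infty(X)\to\pi_\chi$ by
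\[
\cF_\chi f(g)=\int_Xf(x)\,\Delta_{\chi^{-1}}(g^{-1}x)\,dx .
\]

\begin{theorem}[Plancherel formula]\label{thm:A}
For a suitable Haar measure $d\chi$ on $\widehat A$, the transform $\cF$ extends to a unitary isomorphism of $G$-modules
\[
L^2(X)\ \overset\sim\longrightarrow\ \int_{\widehat A_+}^\oplus\pi_\chi\ |d(\la+\nu)|^2\,d\chi .
\]
In particular, $X$ has no discrete series unless it is a point.
\end{theorem}

The proof rests on an evaluation of the integral
\[
I(\la)=\int_K|f_{\la-\rho}(ko)|^2\,dk\qquad(\Re\la\in\rho+\cC).
\]
Let $\theta\in\operatorname{Hom}(\Lambda,\Z)$ be the primitive inward normal of a facet of $\cC$. Let $n_\theta$ be the number of positive roots of $G$ whose coroot restricts to a non-zero multiple of $\theta$. We attach to $\theta$ the \emph{exponent} $\theta(\rho)$. If $2\theta$ is a coroot of $\Phi$, we attach to it also a \emph{second exponent} $\frac12(n_\theta+1)-\theta(\rho)$. Let $\Theta$ be the set of all $W$-translates of the facet normals.

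\begin{theorem}[Product formula]\label{thm:B}
{\rm1)} We have $\Theta=\Theta^+\cup-\Theta^+$, where $\Theta^+=\{\theta\in\Theta:\theta\ge0\text{ on }\cC\}$. Conjugate facet normals have the same exponents, so exponents are attached to all of $\Theta$. The first exponent is positive and the second is non-negative.

\noindent{\rm2)} After rescaling the $f_\nu$ by a positive character of $\Lambda$,
\[
c(\la):=d(\la)I(\la)=\mathrm{const}\cdot
\frac{\prod_{\theta\in\Theta^+}\prod_r\Gamma(\theta(\la)+r)}{\prod_{\alpha\in\Phi^+}\Gamma(\alpha^\vee(\la))},
\]
where $r$ runs over the exponents of $\theta$.
\end{theorem}

\begin{definition}
A \emph{Shintani function} on $X$ of parameter $\la\in\fac$ is a smooth $K$-invariant function $S$ with $zS=z(\la)S$ for all $z\in\cZ$.
\end{definition}

For $X=(G_1\times G')/\operatorname{diag}G'$, such a function is a Shintani function for $(G_1,G')$ in the sense of \cite{Ko}.

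\begin{theorem}[Inversion formula]\label{thm:C}
The Shintani functions of parameter $\la$ are the multiples of a function $S_\la$ with $S_\la(o)=1$, which is entire and $W$-invariant in $\la$. There is $\kappa>0$ such that for all $u\in C_c^\infty(X)^K$,
\[
u=\kappa\int_{i\fa}\widehat u(\la)\,S_\la\,m(\la)\,d\la,\qquad\widehat u(\la)=\int_Xu\,S_{-\la}\,dx ,
\]
where
\[
m(\la)=c(\la)c(-\la)=\mathrm{const}\cdot\frac{\prod_{\theta\in\Theta}\prod_r\Gamma(\theta(\la)+r)}{\prod_{\alpha\in\Phi}\Gamma(\alpha^\vee(\la))}.
\]
\end{theorem}

For $X$ a complex group, Theorem \ref{thm:A} is the formula of Gelfand--Naimark and Harish-Chandra. The decomposition of $L^2$ for symmetric spaces is due to Delorme \cite{De} and van den Ban--Schlichtkrull \cite{BS}. Several non-symmetric spaces were treated by Gan--Gomez \cite{GG}, and in the strongly tempered case one can start from the Plancherel formula of $G$, as in \cite{SV}. For a general real spherical space, Delorme--Knop--Kr\"otz--Schlichtkrull \cite{DKKS} reduce the problem to the twisted discrete series of the boundary degenerations, and Kuit--Sayag \cite{KS} describe the most continuous part. These works leave open which discrete series occur; see also \cite{KKOS}. Theorem \ref{thm:A} shows that for our spaces the most continuous part is everything, which to our knowledge is new in this generality. It is the complex analogue of the decomposition conjectured by Sakellaridis--Venkatesh \cite[\S16]{SV}, since $\widehat A/W$ is the set of tempered Langlands parameters of $\C^\times$ into the dual group of $X$ when that group is defined.

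Theorems \ref{thm:B} and \ref{thm:C} are the counterparts at a complex place of the $p$-adic formulae of Kato--Murase--Sugano \cite{KMS} and Sakellaridis \cite{Sa}; see also \cite{SW}. The idea of reaching all factors from the colors by simple reflections comes from \cite{Sa}. Deducing an inversion formula from a contour shift and a commutation property goes back to Rosenberg \cite{Ro} and, with difference operators, to Cherednik \cite{Ch}.

The plan is as follows. Section \ref{s:pre} collects known facts. In Section \ref{s:diff} we turn $K$-invariant differential operators into difference operators in $\la$ and locate their poles. Theorem \ref{thm:B} is proved in Section \ref{s:prod}, and Theorem \ref{thm:C} in Section \ref{s:inv}. In Section \ref{s:Pl} we apply holomorphic differential operators to the inversion formula and shift contours to obtain Theorem \ref{thm:A}. Section \ref{s:ex} gives examples.

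\section{Preliminary results}\label{s:pre}

We call the elements of $\rho+\Lambda^+$ \emph{lattice points}. A statement about \emph{generic} lattice points is one that holds off an algebraic hypersurface. Such points are Zariski dense in $\fac$. We fix a $\Z$-basis $\mu_1,\dots,\mu_\ell$ of $\Lambda$ contained in $\Lambda^+$.

\subsection{Invariant differential operators}\label{ss:knop}

Let $\cD$ be the algebra of algebraic differential operators on $X$, acting on $C^\infty(X)$ as holomorphic operators. It commutes with its complex conjugate $\overline\cD$. We fix an invariant inner product, and let $\rho_G$ be half the sum of the positive roots of $G$.

\begin{proposition}\label{p:known}
{\rm1) (\cite{BLV})} $\Lambda^+=\Lambda\cap\cC$, $\rho\in\fa$, and $\rho_G-\rho$ is orthogonal to $\fa$.

\noindent{\rm2) (\cite{Kn94})} Each $z\in\cZ$ acts on $V_\la$ by a scalar $z(\la)$. This identifies $\cZ$ with $\C[\fac]^W$ for a finite reflection group $W$, and the order of $z$ is its degree.

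\noindent{\rm3) (\cite[Theorem 1.3 and \S6]{Kn96})} $W$ is the Weyl group of a reduced root system $\Phi\subset\Lambda$ whose coroots are integral on $\Lambda$. It has a basis $\Sigma$ such that
\[
V_\la V_{\rho+\mu}\subset\bigoplus_{\beta\in\N\Sigma}V_{\la+\mu-\beta},
\]
and the $\beta$ that occur span the same cone as $\Sigma$.
\end{proposition}

In 1), the inclusion $\rho\in\fa$ follows from the local structure theorem, because $X$ has an invariant measure. The $\beta$ in 3) are sums of positive roots of $G$. Hence for $\alpha\in\Phi^+$ we have $\alpha^\vee\ge0$ on $\cC$ and $\alpha^\vee(\rho)>0$.

The orbit $X_c=Ko$ is a totally real submanifold of maximal dimension. Let $\delta$ be its invariant probability measure. The transpose $T^t$ of $T\in\cD$ is the same on $(X_c,\delta)$ and on $(X,dx)$, and the formal adjoint on $X$ is $T^*=\overline{T^t}$. Let $V_{\la^*}$ be the summand dual to $V_\la$. The map $*$ extends to a linear involution of $\fa$ that preserves $\Lambda^+$ and $\rho$.

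\begin{lemma}\label{l:star}
There is $w_*\in W$ with $\la^*=-w_*\la$ for all $\la$. Moreover $z^t(\la)=z(-\la)$.
\end{lemma}
\begin{proof}
Integration over $X_c$ gives $z^t(\la^*)=z(\la)$. If $z$ is homogeneous of degree $n$, then $z^t-(-1)^nz$ has lower order, so $z(-\la^*)=z(\la)$. Thus $-\la^*\in W\la$ for every $\la$, and one element of $W$ serves for all $\la$.
\end{proof}

\subsection{Taylor series along the compact form}

Let $\Omega\in\cZ$ be the Casimir operator, so $\Omega(\la)=(\la,\la)-(\rho,\rho)$, and put $\Box=2(\Omega+\overline\Omega)$. On a fixed $K$-type, $\Box$ differs by a constant from the elliptic operator $\sum Y_j^2$, where $Y_j$ runs over an orthonormal basis of the real Lie algebra of $G$. On $K$-invariant functions $\Box=4\Omega$. Hence $K$-finite eigenfunctions of $\Box$ are real analytic. By the Kotake--Narasimhan theorem, so is any $K$-finite $h$ for which the local $L^2$-norms of $\Box^nh$ grow at most exponentially in $n$.

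\begin{lemma}\label{l:taylor}
{\rm1)} For each differential operator $D$ and each $x\in X_c$ there is $z\in\cZ$ such that $Dh(x)=zh(o)$ for all $h\in C^\infty(X)^K$.

\noindent{\rm2)} A $K$-finite real analytic function $h$ with $\langle h,T\delta\rangle=0$ for all $T\in\cD$ is zero.
\end{lemma}
\begin{proof}
Along $X_c$, the holomorphic tangent bundle maps isomorphically onto the complexified normal bundle. The $K$-finite sections of its symmetric powers on $X_c$ are the restrictions of the algebraic sections on $X$. By induction on the transversal order, $T\mapsto T\delta$ is therefore a $K$-isomorphism from $\cD$ onto the space of $K$-finite distributions supported on $X_c$. This gives 2). Averaging over $K$ gives 1).
\end{proof}

\subsection{Zonal polynomials}

Let $\cR=\C[X]\otimes\overline{\C[X]}$ be the algebra of polynomial functions on the real manifold $X$. The algebra $\cR^K$ has the basis
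\[
\psi_\la(x)=d(\la)^{-1}\sum_i|e_i(x)|^2\qquad(\la\in\rho+\Lambda^+),
\]
where $(e_i)$ is an orthonormal basis of $V_\la$ in $L^2(X_c)$. We have $\psi_\la=1$ on $X_c$ and $z\psi_\la=z(\la)\psi_\la$. By Schur orthogonality, the $K$-average of $|f_{\la-\rho}|^2$ is $I(\la)\psi_\la$.

For $\mu\in\Lambda^+$ put $\varphi_\mu=\psi_{\rho+\mu}$. The product $\varphi_\mu\psi_\la$ is a convex combination of the $\psi_{\la+\mu-\beta}$ with $\beta\in\N\Sigma$. On the Cartan component of $V_{\rho+\mu}\otimes V_\la$, multiplication of functions scales squared norms by $I(\la+\mu)/I(\la)I(\rho+\mu)$. Hence the functions $\Psi_\la=c(\la)\psi_\la$ are monic:
\begin{equation}\label{e:monic}
\Psi_{\rho+\mu}\Psi_\la\in\Psi_{\la+\mu}+\sum_{0\ne\beta\in\N\Sigma}\C\,\Psi_{\la+\mu-\beta}.
\end{equation}

\section{Difference operators}\label{s:diff}

Let $\cA=(\cD\otimes\overline\cD)^K$. This algebra acts on $\cR^K$, and contains $\cZ$ and $\cR^K$.

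\subsection{The coefficients $b_\nu$}

\begin{proposition}\label{p:b}
For $Q\in\cA$ there are rational functions $b_\nu=b_\nu^Q$ $(\nu\in\Lambda)$, almost all zero, with the following properties.

\noindent{\rm1)} $Q\psi_\la=\sum_\nu b_\nu(\la)\psi_{\la+\nu}$ at generic lattice points.

\noindent{\rm2)} For $z\in\cZ$, the function $Q^\natural z(\la)=\sum_\nu b_\nu(\la)z(\la+\nu)$ lies in $\cZ$, and equals $(zQ\psi_\la)(o)$ at every lattice point.

\noindent{\rm3)} $b_{w\nu}(w\la)=b_\nu(\la)$ for $w\in W$.

\noindent{\rm4)} $d(\la)\,b^Q_\nu(\la)=d(\la+\nu)\,b_\nu^{Q^t}(-\la-\nu)$.
\end{proposition}
\begin{proof}
Each $T\in\cD$ lies in a finite-dimensional $G$-module, so $TV_\la\subset\bigoplus V_{\la+\nu}$ with $\nu$ in a finite set independent of $\la$. Thus $Q\psi_\la$ is a combination of the $\psi_{\la+\nu}$, with $\nu$ in a fixed finite $W$-stable set. By Lemma \ref{l:taylor}, $(zQ\psi_\la)(o)$ is a $W$-invariant polynomial in $\la$. For generic $\la$ the points $\la+\nu$ are pairwise non-conjugate, so these polynomials determine the coefficients uniquely and rationally. This proves 1)--3).

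For 4), view $\psi_\la$ as the function $d(\la)^{-1}\sum e_i(x)\overline{e_i(x')}$ on $X_c\times X_c$. The integral of $\psi_\la\psi_{\la'}$ there is $d(\la)^{-1}$ if $\la'=\la^*$, and zero otherwise. Hence $d(\la)b_\nu^Q(\la)=d(\la+\nu)b^{Q^t}_{-\nu^*}((\la+\nu)^*)$. Now apply 3) with $w=w_*$.
\end{proof}

Take $Q=\varphi_\mu$. By \eqref{e:monic},
\[
c_\mu(\la):=c(\rho+\mu)\,b^{\varphi_\mu}_\mu(\la)=c(\la+\mu)/c(\la)
\]
at generic lattice points. These rational functions extend to a cocycle $(c_\nu)_{\nu\in\Lambda}$, that is, $c_{\nu+\nu'}(\la)=c_\nu(\la)c_{\nu'}(\la+\nu)$. Property 4) gives
\begin{equation}\label{e:dim}
c_\nu(\la)/c_\nu(-\la-\nu)=d(\la+\nu)/d(\la).
\end{equation}
Exchanging $x$ and $x'$ interchanges $\psi_\la$ and $\psi_{\la^*}$, so
\begin{equation}\label{e:dual}
c_{\mu^*}(\la^*)=\mathrm{const}\cdot c_\mu(\la).
\end{equation}

\subsection{Location of the poles}

We shall use the following observation repeatedly. Let $\nu-\nu'$ be a non-zero element of $\Z\Sigma$. A component of codimension one of the set $\{\la:\la+\nu'\in W(\la+\nu)\}$ comes from a reflection $s_\alpha$. So it has the form $\alpha^\vee(\la+\nu)=k$, where $\nu'=\nu-k\alpha$ and $k\in\Z$.

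\begin{proposition}\label{p:poles}
The function $b^Q_\nu/c_\nu$ has poles only on hyperplanes
\[
\alpha^\vee(\la)=k\quad\text{or}\quad\alpha^\vee(\la+\nu)=-k\qquad(\alpha\in\Phi^+,\ k=1,2,\dots).
\]
If $Q=\varphi_\mu$ and $\nu\in\mu-\N\sigma$ with $\sigma\in\Sigma$, then only $\alpha=\sigma$ occurs.
\end{proposition}
\begin{proof}
The function $b_\nu/c_\nu$ is the coefficient of $\Psi_{\la+\nu}$ in $Q\Psi_\la$. Put $x_i=\Psi_{\rho+\mu_i}$, and write $e_\la=\prod x_i^{s_i}$ for $\la=\rho+\sum s_i\mu_i$. By \eqref{e:monic}, repeated subtraction of leading terms expands each element of $\cR^K[x_1^{-1},\dots,x_\ell^{-1}]$ as a formal series in the monomials $e_\la$. The support of the series lies in finitely many translates of $-\N\Sigma$. The expansion respects products, and $\Psi_\la$ has leading term $e_\la$.

Products of at most $n$ generators of $\cR^K$ span a space of dimension $O(n^\ell)$, so the $x_i$ form a transcendence basis. Therefore $Q$ acts on the series as a differential operator in the $x_i$. This means that
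\[
Qe_\la=\sum_\nu Q_\nu(\la)e_{\la+\nu}
\]
with polynomials $Q_\nu$, and we use this formula for all $\la\in\fac$. For $z\in\cZ$ it reads $ze_\la=z(\la)e_\la+\sum_{\beta>0}z_\beta(\la)e_{\la-\beta}$, where the order is defined by $\N\Sigma$.

The eigenvalue equation for $\Omega$ has a unique solution $F_\la=\sum_{\beta\ge0}a_\beta(\la)e_{\la-\beta}$ with $a_0=1$, and the $a_\beta$ are rational. Each $a_\beta$ is the corresponding coefficient of $\Psi_\la$ at generic lattice points. Hence $zF_\la=z(\la)F_\la$ for all $z\in\cZ$. Write the inverse expansion as $e_\la=\sum_\beta a'_\beta(\la-\beta)F_{\la-\beta}$. For every $z\in\cZ$ we have
\begin{align*}
(z(\la)-z(\la-\beta))\,a_\beta(\la)&=\sum_{0<\beta'\le\beta}z_{\beta'}(\la-\beta+\beta')\,a_{\beta-\beta'}(\la),\\
(z(\la)-z(\la+\beta))\,a'_\beta(\la)&=\sum_{0<\beta'\le\beta}z_{\beta'}(\la+\beta)\,a'_{\beta-\beta'}(\la).
\end{align*}
Thus $a_\beta$ is regular at $\la$ unless $\la-\beta'\in W\la$ for some $0<\beta'\le\beta$. By the observation above, its poles lie on hyperplanes $\alpha^\vee(\la)=k$ with $0<k\alpha\le\beta$. Likewise the poles of $a'_\beta$ lie on hyperplanes $\alpha^\vee(\la)=-k$ with $0<k\alpha\le\beta$.

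Finally, $b_\nu/c_\nu$ is the finite sum of the terms $a_\beta(\la)Q_{\nu'}(\la-\beta)a'_{\beta'}(\la+\nu)$ with $\nu=\nu'-\beta-\beta'$. In the special case, $\nu'\le\mu$ forces $\beta,\beta'\in\N\sigma$.
\end{proof}

\subsection{The leading coefficient}

Write $(x)_k=x(x+1)\cdots(x+k-1)$.

\begin{lemma}\label{l:N}
For $\mu\in\Lambda^+$, the function
\[
N_\mu(\la)=c_\mu(\la)\prod_{\alpha\in\Phi^+}(\alpha^\vee(\la))_{\alpha^\vee(\mu)}
\]
is a polynomial. If $\theta$ is a facet normal and $\theta(\mu)=1$, then $N_\mu$ vanishes on the hyperplane $\theta(\la)=-\theta(\rho)$.
\end{lemma}
\begin{proof}
Let $Q=\varphi_\mu$, and let $\cN$ be the set of $\nu\ne\mu$ with $b_\nu\ne0$. The set $\cN\cup\{\mu\}$ is $W$-stable and lies in $\mu-\N\Sigma$. So $\mu-k\alpha\in\cN$ with $\alpha\in\Phi^+$ implies
\begin{equation}\label{e:k}
1\le k\le\alpha^\vee(\mu).
\end{equation}

Let $\la_1$ be a generic point of a hypersurface. At most one $\nu\in\cN$ satisfies $\la_1+\nu\in W(\la_1+\mu)$, and it has the form $\mu-k\alpha$. Put $z_\nu=\Omega$ for this $\nu$. For every other $\nu$, choose $z_\nu\in\cZ$ separating $\la_1+\nu$ from $\la_1+\mu$. Let $p_\la=\prod_{\nu\in\cN}(z_\nu-z_\nu(\la+\nu))\in\cZ$. By Proposition \ref{p:b},
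\[
g(\la):=(Q^\natural p_\la)(\la)=b_\mu(\la)\,p_\la(\la+\mu)
\]
is a polynomial. Near $\la_1$, the function $p_\la(\la+\mu)$ is a unit, or a unit times $\alpha^\vee(\la+\mu)-k$. By \eqref{e:k}, $N_\mu$ is $g$ times a function regular at $\la_1$. Hence $N_\mu$ is a polynomial.

Now let $\la_0$ be a lattice point with $\theta(\la_0)=\theta(\rho)$, generic in this hyperplane, and take $\la_1=-\la_0=w_*\la_0^*$. Apply Proposition \ref{p:b} 2) at $\la_0^*$. It shows that $z\mapsto Q^\natural z(\la_1)$ is a combination of evaluations at points $\la_1+\nu$, where $\nu\in\mu+\Z\Sigma$ and $\la_0-\nu$ is a lattice point. None of these $\nu$ is $\mu$, since $\theta(\la_0-\mu)<\theta(\rho)$. Add them to $\cN$. If one of them makes $\la_1+\nu$ conjugate to $\la_1+\mu$, then $\nu=\mu-k\alpha$ with
\[
k=\alpha^\vee(\la_0-\nu)=\alpha^\vee(\mu)-\alpha^\vee(\la_0),
\]
so \eqref{e:k} still holds. The previous argument applies, and now $g(\la_1)=0$. Thus $N_\mu(-\la_0)=0$.
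\end{proof}

\section{Proof of Theorem \ref{thm:B}}\label{s:prod}

\subsection{Factorization}

The $N_\mu$ form a cocycle. By the Ore--Sato theorem \cite[Appendix]{Sato}, a rational cocycle on $\Lambda$ is the product of a character, a coboundary $g(\la+\mu)/g(\la)$, and finitely many cocycles $\prod_{j=0}^{\theta(\mu)-1}R_\theta(\theta(\la)+j)$. Here the $\theta$ are pairwise non-proportional primitive integral forms, and the $R_\theta$ are monic rational functions of one variable.

The factors of $g$ that depend on a single integral form can be absorbed in the $R_\theta$. The remaining coboundary is a polynomial of degree zero for $\mu\in\Lambda^+$, so it is $1$. The factor belonging to each $\theta$ is then itself a polynomial for $\mu\in\Lambda^+$. If it has degree zero for some $\mu$ with $\theta(\mu)\ne0$, then $R_\theta=1$. This is the case when $\theta$ takes both signs on $\cC$. The character is positive because $c>0$, and we remove it by rescaling the $f_\nu$. Thus
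\begin{equation}\label{e:sato}
N_\mu(\la)=\prod_{\theta\in\Theta^+}\prod_{j=0}^{\theta(\mu)-1}R_\theta(\theta(\la)+j),
\end{equation}
where, for the moment, $\Theta^+$ denotes a finite set of primitive forms that are $\ge0$ on $\cC$, and $\deg R_\theta>0$. Put $\Theta=\Theta^+\cup-\Theta^+$ and $R_{-\theta}=R_\theta$, and put $R_\theta=1$ for $\theta\notin\Theta$.

If $\theta$ is a facet normal, there is $\mu\in\Lambda^+$ with $\theta(\mu)=1$. By Lemma \ref{l:N},
\begin{equation}\label{e:facet}
\theta\in\Theta^+,\quad R_\theta\text{ is a polynomial},\quad R_\theta(-\theta(\rho))=0 .
\end{equation}

Next let $\mu\in\Lambda^+$ be interior to $\cC$, and let $\la=\la_0+n\mu$ for a generic lattice point $\la_0$. Then $c_\mu(\la)\le c(\rho+\mu)$, by the convexity of the expansion of $\varphi_\mu\psi_\la$. Also $c_\mu(\la)\ge I(\la+\mu)/I(\la)$, which increases with $n$ by the Cauchy--Schwarz inequality. So $c_\mu(\la)$ has degree zero in $n$. As this holds for all such $\mu$,
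\begin{equation}\label{e:bal}
\sum_{\theta\in\Theta^+}(\deg R_\theta)\,\theta=\sum_{\alpha\in\Phi^+}\alpha^\vee .
\end{equation}

\subsection{Invariance under $W$}

\begin{lemma}
$R_{w\theta}=R_\theta$ for all $w\in W$ and $\theta\in\Theta$.
\end{lemma}
\begin{proof}
Let $\theta\in\Theta^+$ and $\theta'=w^{-1}\theta$, and suppose first that $k=\theta'(\mu)>0$ for some $\mu\in\Lambda^+$. Assume either that $\theta$ is not proportional to a coroot, or that $w=s_\sigma$ is a simple reflection and $\theta$ is not proportional to $\sigma^\vee$. Apply Proposition \ref{p:poles} to $Q=\varphi_\mu$ and $\nu=w\mu$. By Proposition \ref{p:b} 3), we find that $c_\mu(w^{-1}\la)/c_{w\mu}(\la)$ has no pole parallel to $\ker\theta$. In the second case the root factors parallel to $\theta$ cancel, since $s_\sigma$ permutes $\Phi^+\setminus\{\sigma\}$. Hence
\[
\prod_{j=0}^{k-1}R_{\theta'}(x+j)/R_\theta(x+j)
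\]
is a polynomial. So $\theta'\in\Theta^+$ and $\deg R_{\theta'}\ge\deg R_\theta$. Exchanging $\theta$ and $\theta'$ shows that the degrees are equal, and then $R_{\theta'}=R_\theta$.

Suppose that $\theta$ is not proportional to a coroot and $\theta'\le0$ on $\cC$. Then $w_*\theta'\ge0$ on $\cC$, so $R_{w_*\theta'}=R_\theta$ by the first case. By \eqref{e:dual} and Lemma \ref{l:star}, $R_{w_*\theta'}=R_{-\theta'}$.

If $\theta$ is proportional to a coroot, it suffices to treat simple reflections. Then either the first case applies or $s_\sigma\theta=-\theta$.
\end{proof}

For $\sigma\in\Sigma$, let $\Theta_\sigma$ be the set of $\theta\in\Theta^+$ with $s_\sigma\theta\notin\Theta^+$. Since $s_\sigma\theta=\theta-\theta(\sigma)\sigma^\vee$, each such $\theta$ has $\theta(\sigma)\ge1$. Applying $1-s_\sigma$ to \eqref{e:bal} gives
\[
\sum_{\theta\in\Theta_\sigma}(\deg R_\theta)\,\theta(\sigma)=2 .
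\]
The involution $-s_\sigma$ preserves $\Theta_\sigma$, and fixes only multiples of $\sigma^\vee$. This leaves three possibilities:
\begin{enumerate}
\item[(a)] $\Theta_\sigma=\{\theta,-s_\sigma\theta\}$ has two elements, and $\deg R_\theta=1$;
\item[(b)] $\Theta_\sigma=\{\theta\}$ with $\theta=\sigma^\vee$, and $\deg R_\theta=1$;
\item[(c)] $\Theta_\sigma=\{\theta\}$ with $2\theta=\sigma^\vee$, and $\deg R_\theta=2$.
\end{enumerate}

The set $\Theta_\sigma$ contains a facet normal. Otherwise, by \eqref{e:facet}, we would have $s_\sigma\cC\subset\cC$, whereas $\sigma^\vee\ge0$ on $\cC$. Every $\theta\in\Theta^+$ is conjugate to an element of some $\Theta_\sigma$: write $w_*$ as a product of simple reflections and stop at the first change of sign. The negative of a facet normal is conjugate under $w_*$ to a facet normal. Hence $\Theta$ is exactly the set of $W$-translates of the facet normals. Moreover $R_\theta$ is a polynomial, of degree two if $2\theta$ is a coroot and of degree one otherwise.

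\subsection{The exponents}

Let $\theta$ be a facet normal. Write $R_\theta(x)=\prod_r(x+r)$, where one of the $r$ is $\theta(\rho)$ by \eqref{e:facet}. Let $d_\theta(x)$, with $x=\theta(\la)$, be the product of the factors in Weyl's formula for $d(\la)$ that depend only on $\theta$. Its degree is $n_\theta$. Put $\epsilon=1$ if $\theta$ is proportional to a coroot of $\Phi$, and $\epsilon=0$ otherwise. In \eqref{e:dim} take $\theta(\nu)=1$ and collect the factors parallel to $\theta$:
\begin{equation}\label{e:dtheta}
\frac{d_\theta(x+1)}{d_\theta(x)}=\Bigl(\frac{x+1}x\Bigr)^{\epsilon}\prod_r\frac{x+r}{x+1-r}.
\end{equation}
Expanding at infinity gives $n_\theta=\epsilon+\sum_r(2r-1)$.

If $\epsilon=0$, then $\theta(\rho)=\frac12(n_\theta+1)>0$. If $\epsilon=1$, then $\theta(\rho)>0$ because positive coroots are positive on $\rho$. When $2\theta$ is a coroot, the other exponent is $r'=\frac12(n_\theta+1)-\theta(\rho)$, and we must show that $r'\ge0$.

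If $n_\theta=0$, then \eqref{e:dtheta} forces $r'=0$. Let $n_\theta>0$. A positive coroot $\gamma^\vee$ of $G$ that restricts to $k\theta$, with $k\ge1$, contributes the zero $\theta(\rho)-\operatorname{ht}(\gamma^\vee)/k$ to $d_\theta$. The simple coroots in its support are $\ge0$ on $\cC$, so they vanish on the facet, and each restricts to a multiple of $\theta$. One of these multiples is non-zero, so $d_\theta$ has a zero $\ge\theta(\rho)-1$. By \eqref{e:dtheta} the function $d_\theta(-x)/d_\theta(x)$ is periodic, hence constant. So $d_\theta$ also has a zero $\le1-\theta(\rho)$, and the corresponding coroot $\gamma^\vee$ has height at least $2\theta(\rho)-1$.

Choose a simple coroot in the support of $\gamma^\vee$ with non-zero restriction. Join it to $\gamma^\vee$ by a chain of positive coroots, adding one simple coroot at a time. All $\operatorname{ht}(\gamma^\vee)$ members of the chain are counted by $n_\theta$. Thus $n_\theta\ge2\theta(\rho)-1$, that is, $r'\ge0$. This proves Theorem \ref{thm:B} 1).

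By \eqref{e:sato}, the formula in 2) holds at the points $\la=\rho+\sum s_i\mu_i$ with large integers $s_i$. Fix all variables but one, say $s_i$. In a right half-plane both sides are holomorphic and $O(C^{\Re s_i}|s_i|^N)$. For the quotient of Gamma functions this follows from Stirling's formula and \eqref{e:bal}. Carlson's theorem, applied in each variable in turn, proves 2) for large $\Re s_i$, and analytic continuation finishes the proof. \qed

\medskip
From now on $c$ and $I=c/d$ denote the meromorphic continuations. The function $m$ is $W$-invariant, and $m=|c|^2$ on $i\fa$. By \eqref{e:dim} we have $m(\la+\nu)/m(\la)=d(\la+\nu)/d(\la)$, so Proposition \ref{p:b} 4) becomes
\begin{equation}\label{e:sym}
m(\la)\,b_\nu^Q(\la)=m(\la+\nu)\,b_\nu^{Q^t}(-\la-\nu).
\end{equation}

\section{Shintani functions and their inversion formula}\label{s:inv}

\subsection{Construction of $S_\la$}

Call a meromorphic family in $C^\infty(X)$ \emph{moderate} if, on each vertical strip, its product with some non-zero polynomial is holomorphic and has polynomially bounded seminorms.

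\begin{proposition}\label{p:S}
{\rm1)} The first assertion of Theorem \ref{thm:C} holds, and $S_\la=\psi_\la$ at lattice points.

\noindent{\rm2)} An identity $\sum_jr_j(\la)D_j\psi_{\la+\nu_j}=0$ at generic lattice points, with $r_j$ rational and $D_j\in\cD\otimes\overline\cD$, remains true with $S$ in place of $\psi$. In particular $QS_\la=\sum b_\nu^Q(\la)S_{\la+\nu}$.

\noindent{\rm3)} The family $J_\la=I(\la)S_\la$ is moderate, and it is the $K$-average of $\Delta_{(\la,\la)}$.
\end{proposition}
\begin{proof}
A Shintani function is analytic, and by Lemma \ref{l:taylor} its value at $o$ determines its Taylor series. This gives uniqueness.

Let $\la=\rho+\sum s_i\mu_i$ with all $\Re s_i$ large. The function $\Delta_{(\la,\la)}=\prod|f_{\mu_i}|^{2s_i}$ is an eigenfunction of $\cZ$, because on the open $B$-orbit this is a polynomial identity in $\la$ that holds at lattice points. Its $K$-average $J_\la$ is a Shintani function with $J_\la(o)=I(\la)\ne0$. It is bounded on vertical strips, locally uniformly on $X$. Its derivatives are polynomially bounded by elliptic estimates. Put $S_\la=J_\la/I(\la)$. By Lemma \ref{l:taylor}, the Taylor coefficients of $S_\la$ along $X_c$ are the $W$-invariant polynomials that interpolate those of $\psi_\la$. Analyticity now gives 2) in this region.

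For $Q=\varphi_{\mu^*}$ the coefficient $b_{-\mu}$ is non-zero, since $-\mu=w_*\mu^*$. We isolate this term of $QS_\la$ by applying elements of $\cZ$, and get $S_{\la-\mu}=D(\la)S_\la$ for a rational family $D(\la)$ of differential operators. Since $I(\la-\mu)/I(\la)$ is rational, this continues $J_\la$ to a moderate family on $\fac$.

Suppose that $S_\la$ had a pole. Its leading Laurent coefficient at a generic point of the polar set would be a non-zero $K$-invariant eigenfunction of $\Box$ with zero Taylor series, which is impossible. So $S_\la$ is entire. The remaining assertions follow from uniqueness and analytic continuation.
\end{proof}

\subsection{Shifting contours}

\begin{lemma}\label{l:reg}
For $\nu\in\Lambda$, the segment from $0$ to $-\nu$ has a convex neighborhood $U_\nu\subset\fa$ such that $m\,b_\nu^Q$ is holomorphic on $U_\nu+i\fa$ for every $Q\in\cA$.
\end{lemma}
\begin{proof}
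We have
\[
m(\la)\,b_\nu(\la)=c(\la+\nu)\,c(-\la)\,(b_\nu/c_\nu)(\la).
\]
The poles lie in a locally finite family of hyperplanes $\eta(\la)=a$, independent of $Q$, where $a$ is real and $\eta\in\Theta\cup\Phi^\vee$. Suppose that such a hyperplane meets the segment. Choose the sign of $\eta$ so that $\eta(\nu)\ge0$. Then
\[
\eta(\la)\le0\le\eta(\la+\nu)
\]
on the hyperplane. Applying $w_*$ to $\la$ and $\nu$ if necessary, we may assume that $\eta\ge0$ on $\cC$. By Proposition \ref{p:poles}, $b_\nu/c_\nu$ has no pole on this hyperplane. Neither has $c(\la+\nu)$ or $c(-\la)$, because the exponents are non-negative. Indeed, an exponent zero can occur only as a second exponent, and then the pole of $\Gamma(\theta)$ at $\theta=0$ is cancelled by $\Gamma(2\theta)^{-1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
The family $m(\la)\widehat u(\la)S_{\la+\nu}$ is a rational multiple of $\bigl(\int uJ_{-\la}\,dx\bigr)J_{\la+\nu}$, and $\widehat{\Omega u}=\Omega(\la)\widehat u$. So on any vertical strip, its product with a suitable polynomial decreases rapidly in $C^\infty(X)$. By Cauchy's estimates, division by a polynomial preserves rapid decrease on smaller tubes wherever the quotient is holomorphic. This justifies all the integrals and contour shifts below.

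Let $\mathcal Tu=\int_{i\fa}\widehat uS_\la m\,d\la$. This defines a continuous map $C_c^\infty(X)^K\to C^\infty(X)^K$. For $Q\in\cR^K$ we have $Q^t=Q$. Using Lemma \ref{l:reg} and then \eqref{e:sym}, we get
\begin{align*}
Q\mathcal Tu&=\sum_\nu\int_{i\fa}\widehat u(\la)\,b_\nu(\la)\,m(\la)\,S_{\la+\nu}\,d\la\\
&=\sum_\nu\int_{i\fa}\widehat u(\la-\nu)\,b_\nu(-\la)\,m(\la)\,S_\la\,d\la=\mathcal T(Qu).
\end{align*}
Since $\cR^K$ is dense in $C^\infty(X)^K$, the operator $\mathcal T$ is multiplication by a function $h\in C^\infty(X)^K$. It commutes with $\Box$. Testing this on functions that are locally equal to $1$ and to $\bar h$ gives $\sum|Y_jh|^2=0$, so $h$ is constant. Finally $\langle\mathcal Tu,u\rangle=\int|\widehat u|^2m\,d\la$ is positive for suitable $u$, so $h>0$.
\end{proof}

\section{Proof of Theorem \ref{thm:A}}\label{s:Pl}

\subsection{Passing to arbitrary $K$-types}

Let $T\in\cD$. By Proposition \ref{p:S} 2), there is a finite decomposition
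\[
TS_\la=\sum_\nu E_\nu(T;\la),
\]
where $\cZ$ acts on $E_\nu$ through $\la+\nu$, and $\overline\cZ$ acts on it as on $S_\la$. Each $E_\nu$ is obtained from $TS_\la$ by applying elements of $\cZ$ with coefficients rational in $\la$.

Let $T'\in\cD$, and let $Q\in\cA$ be the $K$-average of $T'^*T$. The operator $T'^*$ is antiholomorphic, so it commutes with $\cZ$. Hence
\begin{equation}\label{e:Eb}
\langle E_\nu(T;\la),T'\delta\rangle=b_\nu^Q(\la).
\end{equation}
It follows that $mE_\nu$ is holomorphic on $U_\nu+i\fa$. Indeed, by Lemma \ref{l:reg}, a leading Laurent coefficient would be a $K$-finite eigenfunction of $\Box$ orthogonal to all $T'\delta$, hence zero by Lemma \ref{l:taylor}. We apply $T$ to the inversion formula and move the contour of each term half way along its segment:
\begin{equation}\label{e:shift}
Tu=\kappa\sum_\nu\int_{\Re\la=-\nu/2}\widehat u(\la)\,m(\la)\,E_\nu(T;\la)\,d\la .
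\end{equation}
These contours are precisely the components of $\widehat A$, and we have crossed no pole.

\subsection{Identification of the integrand}

For a $K$-finite vector $v$ of $\pi_\chi$, define the Poisson transform $\cP_\chi v=\int_Kv(k)\,k\Delta_\chi\,dk$. On $\widehat A$ we have $\bar\la=-\la-\nu$, hence $\overline{\Delta_\chi}=\Delta_{\chi^{-1}}$ and
\[
\langle\cP_\chi v,f\rangle=\langle v,\cF_\chi f\rangle .
\]
This formula also defines $\cF_\chi(T\delta)$. The representation $\pi_\chi$ is irreducible if $y$ is not orthogonal to any root in the nilradical of $P$ \cite[Theorem 14.93]{Kna}. So $\cP_\chi$ is injective for almost all $\chi$. By Lemma \ref{l:taylor}, every $K$-finite vector of $\pi_\chi$ then has the form $\cF_\chi(T\delta)$.

\begin{proposition}\label{p:id}
For almost all $\chi=(\la+\nu,\la)\in\widehat A$ and all $T\in\cD$,
\[
m(\la)E_\nu(T;\la)=|d(\la+\nu)|^2\,\cP_\chi\cF_\chi(T\delta).
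\]
\end{proposition}
\begin{proof}
{\it Step 1.} Write $f^\la=f_{\la-\rho}$, a multivalued function on the open $B$-orbit. At lattice points, $Tf^\la\in\sum_\nu U(\mathfrak g)f^{\la+\nu}$. After decomposing $T$ into weight vectors, this says that a finite linear system with coefficients polynomial in $\la$ is solvable. So it holds for generic $\la$, with rational coefficients. For generic $\la$, the module $U(\mathfrak g)f^{\la+\nu}$ is an irreducible generalized Verma module, and the $\nu$-component of $Tf^\la$ depends $P$-equivariantly on $T$. It therefore defines a holomorphic differential operator $D_\nu(T;\la)$ between twisted line bundles on $G/P$. This operator acts in the variable $g$, is rational in $\la$, and satisfies
\begin{equation}\label{e:D}
T\bigl(g\Delta_{(\la,\la')}\bigr)=\sum_\nu D_\nu(T;\la)\bigl(g\Delta_{(\la+\nu,\la')}\bigr)\qquad(\la'\in\la+\Lambda).
\end{equation}
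For $z\in\cZ$ we have
\begin{equation}\label{e:comp}
D_\nu(T_1zT_2;\la)=\sum_{\nu_1+\nu_2=\nu}z(\la+\nu_2)\,D_{\nu_2}(T_2;\la)\,D_{\nu_1}(T_1;\la+\nu_2).
\end{equation}
For $\mu\in\Lambda^+$, the operators $D_\mu$ and $D_{-\mu}$ are non-zero for suitable $T\in\C[X]$, because $b_\mu^{\varphi_\mu}$ and $b_{-\mu}^{\varphi_{\mu^*}}$ are non-zero. By \eqref{e:comp}, every $D_\nu$ is non-zero for some $T$.

Let $\one$ be the spherical vector of $\pi_{(\la,\la)}$ with $\one|_K=1$. Averaging \eqref{e:D} over $K$ and integrating by parts on $G/P$ gives
\begin{equation}\label{e:E}
I(\la)E_\nu(T;\la)=\cP_\chi\bigl(D_\nu(T;\la)^t\one\bigr).
\end{equation}
Next apply \eqref{e:D} to $T^t$ and $\chi^{-1}$, and integrate over $X_c$. The integrals of $g\Delta_{(\la_1,\la_2)}$ over $X_c$ are $K$-invariant sections, so they vanish unless $\la_1=\la_2$. This gives
\begin{equation}\label{e:F}
\cF_\chi(T\delta)=I(-\la)\,D_\nu(T^t;-\la-\nu)\one .
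\end{equation}
Both formulae are obtained first where the integrals converge, and then by continuation.

{\it Step 2.} By \eqref{e:E}, we can write $mE_\nu(T;\la)=\cP_\chi v(T)$. By \eqref{e:Eb} and \eqref{e:sym}, the form
\[
(T,T')\mapsto\langle v(T),\cF_\chi(T'\delta)\rangle=m(\la)\,b^Q_\nu(\la)
\]
is Hermitian when $\chi\in\widehat A$. So $v(T)$ depends only on $\cF_\chi(T\delta)$. The resulting endomorphism of $\pi_\chi$ commutes with $K$ and with the holomorphic action of $\mathfrak g$, hence with the whole real Lie algebra. By Schur's lemma it is a scalar, which we write as $d(\la)d(-\la)\omega_\nu(\la)$. In view of \eqref{e:E} and \eqref{e:F}, the two sides of
\begin{equation}\label{e:omega}
D_\nu(T;\la)^t=\omega_\nu(\la)\,D_\nu(T^t;-\la-\nu)
\end{equation}
agree on $\one$. They commute with the antiholomorphic action of $\mathfrak g$, for which $\one$ is cyclic when $\la$ is generic. So \eqref{e:omega} holds, and $\omega_\nu$ is rational. Substituting \eqref{e:comp} in \eqref{e:omega} and varying $z$, we obtain
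\[
\omega_{\nu_1+\nu_2}(\la)=\omega_{\nu_2}(\la)\,\omega_{\nu_1}(\la+\nu_2).
\]

{\it Step 3.} We compute $\omega_\mu$ for $\mu\in\Lambda^+$, taking $T=T'=f_\mu$. Then $Q=I(\rho+\mu)\varphi_\mu$, so
\[
m(\la)\,b_\mu^Q(\la)=\frac{c(-\la)\,c(\la+\mu)}{d(\rho+\mu)}=\frac{|c(\la+\mu)|^2}{d(\rho+\mu)} .
\]
The restriction of $\Delta_\chi$ to $X_c$ has weight $\mu$, and its inner product with $f_\mu$ is $I(\la+\mu)$. So its component in $V_{\rho+\mu}$ is $f_\mu\,I(\la+\mu)/I(\rho+\mu)$. Schur orthogonality gives
\[
\|\cF_\chi(f_\mu\delta)\|^2=|I(\la+\mu)|^2/d(\rho+\mu).
\]
The scalar of Step 2 is therefore $|d(\la+\mu)|^2=d(\la+\mu)d(-\la)$. In other words, $\omega_\mu=d(\la+\mu)/d(\la)$. Since $\Lambda^+$ generates $\Lambda$, the cocycle relation gives $\omega_\nu=d(\la+\nu)/d(\la)$ for all $\nu$.
\end{proof}

\subsection{Completeness}

Let $\cH_0$ be the span of the functions $Tu$, with $T\in\cD$ and $u\in C_c^\infty(X)^K$. It is stable under $K$, $\cZ$ and $\overline\cZ$. By Lemma \ref{l:taylor},
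\begin{equation}\label{e:perp}
\text{a $K$-finite analytic function orthogonal to $\cH_0$ is zero.}
\end{equation}
Indeed, for such a function $h$ the $K$-average of every $T^*h$ vanishes.

The $K$-average of $T^*\cP_\chi v$ is a Shintani function of parameter $\la+\nu$. Integrating it against $\bar u$ shows that $\cF_\chi(Tu)=\widehat u(\la)\cF_\chi(T\delta)$. The integrand in \eqref{e:shift} is invariant under the action of $W$ on $(\nu,\la)$. So Proposition \ref{p:id} gives
\begin{equation}\label{e:inv}
f=\int_{\widehat A_+}\cP_\chi\cF_\chi f\,d\varpi(\chi)\qquad(f\in\cH_0),
\end{equation}
where $d\varpi=\kappa|W|\,|d(\la+\nu)|^2\,d\chi$. The integrand decreases rapidly in $C^\infty(X)$.

Let $\widehat\cH=\int^\oplus_{\widehat A_+}\pi_\chi\,d\varpi$. Fix a $K$-type $\tau$, and work in the $\tau$-isotypic subspaces. Only finitely many $\nu$ then occur. The operator $\Box$ is essentially self-adjoint on smooth vectors, and acts on $\pi_\chi$ by
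\[
\Box(\chi)=|\nu|^2-4|y|^2-4|\rho|^2 .
\]
Choose $a>0$ such that $a-\Box\ge0$ on both $L^2(X)_\tau$ and $\widehat\cH_\tau$.

{\it Isometry.} Insert the factor $\cos\bigl(t\sqrt{a-\Box(\chi)}\bigr)$ in \eqref{e:inv}. We get a smooth solution of $\partial_t^2h=(\Box-a)h$ with initial data $(f,0)$. The principal symbol of $\sum Y_j^2$ defines a complete metric on $X$, so smooth solutions are unique by finite propagation speed. Hence this solution is $\cos\bigl(t\sqrt{a-\Box}\bigr)f$. Cosine transforms determine measures on a half-line, so
\[
\langle F(\Box)f,f'\rangle=\int_{\widehat A_+}F(\Box(\chi))\,\langle\cF_\chi f,\cF_\chi f'\rangle\,d\varpi\qquad(f,f'\in\cH_0)
\]
for every bounded Borel function $F$. The vectors $F(\Box)f$ span a dense subspace of $L^2(X)_\tau$. Indeed, if $h$ is orthogonal to them and $F$ has compact support, then $F(\Box)h$ is analytic and vanishes by \eqref{e:perp}. We thus obtain an isometry $U:L^2(X)_\tau\to\widehat\cH_\tau$ that commutes with $\Box$ and equals $\cF$ on $\cH_0$.

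{\it Surjectivity.} The image of $U$ is stable under multiplication by the functions $F(\Box(\chi))\,z(\la+\nu)\,z'(\la)$, with $F\in C_c(\mathbb R)$ and $z,z'\in\cZ$. These span a self-adjoint algebra that separates the points of $\widehat A_+$. So the image is a decomposable subspace. Its fibers contain the $\tau$-component of $\cF_\chi(\cH_0)$, which is all of $(\pi_\chi)_\tau$ for almost every $\chi$. Hence $U$ is onto.

{\it Equivariance.} Let $v\in\widehat\cH_\tau$ be supported in a compact set that avoids the poles of $\Delta_\chi$. The functions $U^*v$ and $\int\cP_\chi v(\chi)\,d\varpi$ are analytic, and have the same inner products with $\cH_0$. By \eqref{e:perp} they are equal. Therefore $Uf=\cF f$ for all $K$-finite $f\in C_c^\infty(X)$, and by expansion in $K$-types for all $f\in C_c^\infty(X)$. Since each $\cF_\chi$ is $G$-equivariant, so is $U$.

Finally, if $X$ is not a point then $\fa\ne0$, and each level set of $\Box(\chi)$ has measure zero. So $\Box$ has no eigenvector in $L^2(X)$, and there are no discrete series. \qed

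\section{Examples}\label{s:ex}

\begin{example}
Let $X=(GL(n+1,\C)\times GL(n,\C))/\operatorname{diag}GL(n,\C)$, and write $\la=(a,b)$. The cone $\cC$ is given by the interlacing inequalities, and $\Phi$ is the root system of $G$. We find $\Theta=\{\pm(a_i+b_j)\}$, with all exponents equal to $\frac12$. So the inversion formula for the Shintani functions of the pair $(GL(n+1,\C),GL(n,\C))$ has the density
\[
m(a,b)=\mathrm{const}\cdot\frac{\prod_{i,j}\Gamma(\frac12+a_i+b_j)\,\Gamma(\frac12-a_i-b_j)}{\prod_{i\ne k}\Gamma(a_i-a_k)\prod_{j\ne l}\Gamma(b_j-b_l)} .
\]
The numerator is the central value of the Rankin--Selberg $L$-factor times that of its dual, as expected in this strongly tempered case.
\end{example}

\begin{example}
Let $X=Spin(9,\C)/Spin(7,\C)$, which is neither symmetric nor tempered. Here $\Lambda^+=\N\omega_1+\N\omega_4$. Write $\la=x\varepsilon_1+x'(\varepsilon_2+\varepsilon_3+\varepsilon_4)$. The positive coroots are $2x$ and $2x'$, and $\rho$ is the point $(x,x')=(\frac72,\frac32)$. The facet normals are $x-x'$ and $2x'$, with exponents $2$ and $3$. Hence
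\[
c(\la)=\mathrm{const}\cdot\frac{\Gamma(x-x'+2)\,\Gamma(x+x'+2)\,\Gamma(2x'+3)}{\Gamma(2x)\,\Gamma(2x')} .
\]
The space $L^2(X)$ is a direct integral of representations induced from unitary characters of the parabolic subgroup whose Levi factor has the simple roots $\alpha_2,\alpha_3$.
\end{example}

\section{Concluding remarks}

Our theorems concern complex groups and reductive stabilizers, and we have not evaluated the constant $\kappa$. Two questions remain.

\begin{problem}
(A) Extend Theorem \ref{thm:A} to spherical subgroups that are not reductive.

\noindent(B) For a real form of $X$, obtain the discrete series as residues in a contour shift like \eqref{e:shift}.
\end{problem}

\begin{remark}
1) Reductivity of $H$ supplies the compact form $X_c$, on which Sections \ref{s:pre}--\ref{s:prod} depend.

\noindent2) Theorem \ref{thm:B} is a statement about the complex variety, so it is available for every real form. What is special to complex groups is that the $K$-finite distributions supported on $Ko$ are all obtained from $\delta$ by holomorphic operators. This is what reduces every $K$-type to the scalar statement of Lemma \ref{l:reg}.
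\end{remark}

\end{document}
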